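\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Lb}{\underline{L}}
\newcommand{\Om}{\langle\Omega\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Dw}{\Delta_\omega}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Global Regularity for $(3+1)$ Maxwell--Dirac]
{Global Regularity and Scattering for the $(3+1)$ Dimensional Maxwell--Dirac Equations with Scale Invariant Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global regularity and modified scattering for the massless Maxwell--Dirac equations in $(3+1)$ dimensions, for smooth data which are small only in a scale invariant norm. The spinor is measured in the charge space $L^2$ and the potential in $\dot B^{1/2}_{2,1}$, both with additional regularity in the angular variable. The proof rests on a maximal estimate along light rays for the Dirac equation with a time dependent Coulomb potential, and on a gauge in which the rest of the potential is perturbative.
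\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the global behavior of the massless Maxwell--Dirac equations on $(3+1)$ dimensional Minkowski space. Let $\alpha^1,\alpha^2,\alpha^3$ be the Dirac matrices, so that $\alpha^j\alpha^k+\alpha^k\alpha^j=2\delta^{jk}$. The unknowns are a spinor $\psi$ with values in $\mathbb{C}^4$ and a real one--form $A=(A_0,\mathbf{A})$. Setting $\mathbf{E}=\nabla A_0-\partial_t\mathbf{A}$, $\mathbf{H}=\operatorname{curl}\mathbf{A}$ and $\mathbf{J}=\langle\alpha\psi,\psi\rangle$, the equations are:
\begin{gather}
 (\partial_t+\alpha\cdot\nabla)\psi \ = \ i(A_0+\alpha\cdot\mathbf{A})\psi\ , \label{dirac}\\
 \operatorname{div}\mathbf{E}=|\psi|^2\ ,\qquad \partial_t\mathbf{E}-\operatorname{curl}\mathbf{H}=-\mathbf{J}\ . \label{maxwell}
\end{gather}
They are invariant under the gauge transformations $(\psi,A)\mapsto(e^{i\vartheta}\psi,A+d\vartheta)$. In the Lorenz gauge $\partial_tA_0=\operatorname{div}\mathbf{A}$, and with $\Box=\partial_t^2-\Delta$, the system \eqref{maxwell} becomes:
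\begin{equation}
 \Box A \ = \ (-|\psi|^2,\mathbf{J})\ . \label{lorenz}
\end{equation}
We prescribe the data in the usual way:
\begin{equation}
 \psi(0)=\psi_0\ ,\qquad A(0)=(\Delta^{-1}|\psi_0|^2,\mathbf{a})\ ,\qquad \partial_tA(0)=(0,\dot{\mathbf{a}})\ , \label{data}
\end{equation}
where $\mathbf{a}$ and $\dot{\mathbf{a}}$ are divergence free. The Lorenz condition then propagates.

The equations are also invariant under the scaling:
\begin{equation*}
 (\psi,A)(t,x)\ \mapsto\ (\lambda^{3/2}\psi,\lambda A)(\lambda t,\lambda x)\ .
\end{equation*}
This preserves the conserved charge $\|\psi\|_{L^2}^2$, and it preserves the $\dot H^{1/2}$ norm of the potential. It is therefore natural to ask whether smallness at this level of regularity is enough to rule out singularities.

Let us recall what is known. Local existence goes back to Gross \cite{Gr}. After work of Bournaveas \cite{Bo} and Masmoudi--Nakanishi \cite{MN}, D'Ancona, Foschi and Selberg \cite{DFS} found the null structure of the full system and proved local well posedness for $\psi_0\in H^\sigma$, for every $\sigma>0$. Global results in three dimensions, which mostly concern the massive equations, ask for smallness in weighted Sobolev spaces; see Georgiev \cite{Ge}, Flato--Simon--Taflin \cite{FST}, Psarelli \cite{Ps}, and Herr--Ifrim--Spitz \cite{HIS}. In two dimensions the charge is subcritical, and D'Ancona--Selberg \cite{DS} proved global well posedness. At the scale invariant regularity, Gavrus and Oh \cite{GO} proved small data global well posedness for the massless equations in four and more spatial dimensions. To our knowledge, no global theorem for data small in a norm at the level of the charge has been available in the physical dimension, with or without angular regularity.

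There are two obstructions in dimension three. The first is that waves may concentrate along one null direction, so that the Strichartz estimates are too weak for a quadratic equation. The second is that the charge creates a potential of size $1/r$. Its effect on a wave is the same at every dyadic distance, so it cannot be treated as a perturbation.

We deal with the first obstruction by an idea of Sterbenz \cite{St1,St2}, which he used to solve the $(4+1)$ dimensional Yang--Mills equations at the scaling. The rotations $\Omega_{jk}=x_j\partial_k-x_k\partial_j$ are dimensionless, so they can be added to a scale invariant norm, and they penalize angular concentration. This is exploited twice: angular derivatives are spent to improve the linear estimates, and the lack of concentration is used to put the coefficient of a high frequency wave in a space of $L^1(L^\infty)$ type. Angular regularity has also been used for the cubic Dirac equation \cite{MNNO}, and for the Dirac--Klein--Gordon system at the scaling \cite{Wa,CH}. Neither of those problems has a long range potential.

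Our proof has the same two parts. First, we show that half an angular derivative buys an $L^2$ bound for the supremum of $r\psi$ along radial light rays. Because of the second obstruction, we prove this for the Dirac operator which contains the spherical average of the Coulomb potential. That operator still commutes with rotations. Second, we recover the half derivative when solving Maxwell's equations. In a gauge built from the Hodge decomposition on spheres, the remaining potential is then a small perturbation. Writing $\Om=(1-\sum_{j<k}\Omega_{jk}^2)^{1/2}$, acting on components, our result is as follows:

\begin{thm}[Global regularity]\label{main}
Let $s>\frac32$. There are constants $\eps_0,C>0$ with the following property. Let $\psi_0,\mathbf{a},\dot{\mathbf{a}}$ be Schwartz functions, with $\mathbf{a},\dot{\mathbf{a}}$ real and divergence free, such that:
\begin{equation}
 \eps\ :=\ \|\Om^s\psi_0\|_{L^2}+\|\Om^{s+2}\mathbf{a}\|_{\dot B^{1/2}_{2,1}}+\|\Om^{s+2}\dot{\mathbf{a}}\|_{\dot B^{-1/2}_{2,1}}\ \leqslant\ \eps_0\ . \label{small}
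\end{equation}
Then the smooth solution of \eqref{dirac}, \eqref{lorenz}, \eqref{data} exists for all $t\in\R$, and:
\begin{equation}
 |x|\,|\psi(t,x)|\ \leqslant\ g(t-|x|)+g(t+|x|)\ ,\qquad \|g\|_{L^2(\R)}\leqslant C\|\Om^s\psi_0\|_{L^2}\ , \label{envelope}
\end{equation}
for some function $g$. Moreover, there is a real locally Lipschitz function $\vartheta$, vanishing at $t=0$, such that $\widetilde\psi=e^{i\vartheta}\psi$ satisfies:
\begin{equation}
 \|\Om^s\widetilde\psi\|_{L^\infty(L^2)}+\sup_{R>0}R^{-\frac12}\|\Om^s\widetilde\psi\|_{L^2(\R\times\{|x|<R\})}\ \leqslant\ C\|\Om^s\psi_0\|_{L^2}\ . \label{stability}
\end{equation}
\end{thm}

The same estimates describe the spinor for large times. For $t>0$ and $x=r\omega$, let $\Theta$ be the integral of the potential along the outgoing ray which arrives at $(t,x)$:
\begin{equation*}
 \Theta(t,x)\ =\ \int_{\max(t-r,0)}^t(A_0+\omega\cdot\mathbf{A})\big(t',(t'-t+r)\omega\big)\,dt'\ .
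\end{equation*}

\begin{thm}[Modified scattering]\label{scatter}
For the solution of Theorem \ref{main} there is a radiation field $\Psi_\infty\in L^2(\R\times\Sp)$, with $\|\Psi_\infty\|_{L^2}=\|\psi_0\|_{L^2}$, such that:
\begin{equation*}
 \lim_{t\to\infty}\big\|\psi(t,x)-r^{-1}e^{i\Theta(t,x)}\Psi_\infty(t-r,\omega)\big\|_{L^2(\R^3)}\ =\ 0\ .
\end{equation*}
The analogous statement holds as $t\to-\infty$.
\end{thm}

\begin{rem}
As in the work of Rodnianski--Tao \cite{RT} on the Maxwell--Klein--Gordon equations, smoothness and decay are assumed only qualitatively. All constants depend on $s$ alone. In particular the charge may be spread over arbitrarily many frequencies and distances from the origin. We do not claim uniqueness or continuous dependence for data which merely have finite norm \eqref{small}.
\end{rem}

\begin{rem}
We have not tried to minimize the number of angular derivatives, and the problem with no angular derivatives remains open. For a spinor of mass $m>0$, the proof gives existence and the same bounds for $|t|<\eps_0/m$; see Remark \ref{mass}.
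\end{rem}

\section{Notation and preliminary setup}

We write $a\lesssim b$ if $a\leqslant Cb$ with $C$ depending only on $s$. The letters $R,R'$ range over $2^{\mathbb{Z}}$, and $\cM$ is the Hardy--Littlewood maximal operator on $\R$. By time reversal we only consider $t\geqslant0$. We use the null coordinates:
\begin{equation*}
 u=t-r\ ,\quad v=t+r\ ,\quad L=\partial_t+\partial_r=2\partial_v\ ,\quad \Lb=\partial_t-\partial_r=2\partial_u\ .
\end{equation*}
A function of $(t,x)$ is regarded as a function of $(t,r)$ with values in functions of $\omega\in\Sp$. Double integrals are taken with respect to $dt\,dr$ unless otherwise indicated. We write $|f|_\sigma$ for the $H^\sigma(\Sp)$ norm, and recall that:
\begin{equation}
 |fh|_{\sigma'}\ \lesssim\ |f|_\sigma|h|_{\sigma'}\ ,\qquad \sigma>1\ ,\quad |\sigma'|\leqslant\sigma\ . \label{product}
\end{equation}
The operator $\Dw^{-1}$ inverts the Laplacian of $\Sp$ on functions of mean zero, and annihilates constants. For a one--form we set $A_L=A_0+\omega\cdot\mathbf{A}$ and $A_{\Lb}=A_0-\omega\cdot\mathbf{A}$. The subscript $T$ denotes the part of a vector tangent to the spheres.

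\subsection{The Dirac equation in polar coordinates}

Let $\alpha_r=\alpha\cdot\omega$ and $K=1-\sum_{j<k}\alpha^j\alpha^k\Omega_{jk}$. We recall that $K$ is self--adjoint on $L^2(\Sp)$, anticommutes with $\alpha_r$, satisfies $K(K-1)=-\Dw$, and has nonzero integer eigenvalues. On spinors we use $\big||K|^\sigma f\big|_0$ as the definition of $|f|_\sigma$. One has $r\,\alpha\cdot\nabla\psi=\alpha_r(\partial_r-K/r)(r\psi)$. Thus, with $\Psi=r\psi$ and $\Psi_\pm=\frac12(1\pm\alpha_r)\Psi$, equation \eqref{dirac} reads:
\begin{equation}
\begin{split}
 (L-iA_L)\Psi_+\ &=\ (K/r+i\alpha\cdot A_T)\Psi_-\ ,\\
 (\Lb-iA_{\Lb})\Psi_-\ &=\ (-K/r+i\alpha\cdot A_T)\Psi_+\ .
\end{split}\label{polar}
\end{equation}
If a source $F/r$ is added to the right hand side of \eqref{dirac}, conservation of charge takes the form:
\begin{equation}
 L|\Psi_+|_0^2+\Lb|\Psi_-|_0^2\ =\ 2\re\langle F,\Psi\rangle_{L^2(\Sp)}\ . \label{charge}
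\end{equation}

\subsection{Circular means and the wave equation}

For $|z|\leqslant1$, let $\cP(z)f(\omega)$ be the mean of $f$ over the circle $\{\theta\in\Sp:\theta\cdot\omega=z\}$. On spherical harmonics of degree $\ell$ this is multiplication by the Legendre polynomial $P_\ell(z)$. The classical bounds for $P_\ell$ and $P_\ell'$ (see \cite[Theorem 7.32.2]{Sz}) give:
\begin{align}
 |\cP(z)f|_\sigma&\leqslant|f|_\sigma\ , & |\cP(z)f|_\sigma&\lesssim(1-z^2)^{-\frac14}|f|_{\sigma-\frac12}\ ,\label{leg0}\\
 |\cP'(z)f|_\sigma&\lesssim|f|_{\sigma+2}\ , & |\cP'(z)f|_\sigma&\lesssim(1-z^2)^{-\frac34}|f|_{\sigma+\frac12}\ .\label{leg1}
\end{align}
The estimates on the right play the role of the angular concentration estimates of \cite{St1}.

Let $\Box^{-1}$ denote the solution operator with zero data, and set $\cG f=r\,\Box^{-1}(f/r)$. Kirchhoff's formula in polar coordinates is:
\begin{equation}
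 \cG f(t,r)\ =\ \frac12\iint_{t'>0}\cK f(t',r')\,dt'dr'\ ,\qquad \cK=\mathbf{1}_{\{u'<u<v'<v\}}\cP(z)\ , \label{green}
\end{equation}
where $z=(r^2+r'^2-(t-t')^2)/(2rr')$. Equivalently:
\begin{equation}
 1-z=\frac{2(u-u')(v-v')}{(v-u)(v'-u')}\ ,\qquad 1+z=\frac{2(v'-u)(v-u')}{(v-u)(v'-u')}\ . \label{zform}
\end{equation}
Next, let $\cR h(y,\theta)$ be the integral of $h$ over the plane $x\cdot\theta=y$. By Radon inversion, if $h_0,h_1$ are Schwartz then the free wave $\phi$ with data $(\Delta^{-1}h_0,h_1)$ is the mean over $\theta\in\Sp$ of $2k(t+x\cdot\theta,\theta)$, with $k$ as below. That is:
\begin{equation}
 r\phi(t,r)=\int_u^v\cP\Big(\frac{y-t}{r}\Big)k(y)\,dy\ ,\qquad k=-\frac1{4\pi}(\cR h_0+\partial_y\cR h_1)\ . \label{plane}
\end{equation}

\subsection{Local theory}

Write $J=(-|\psi|^2,\mathbf{J})$. In the Lorenz gauge $A-\Box^{-1}J$ is a free wave, all of whose derivatives are bounded on bounded time intervals. Standard energy estimates give a unique solution $\psi\in C([0,T^*);H^2)$, whose $H^2$ norm is unbounded if $T^*<\infty$. Derivatives and polynomial weights persist, so $\psi$ is smooth in $t$ with values in the Schwartz class. We will use the following gauge invariant criterion.

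\begin{lem}[Continuation]\label{continuation}
If $T^*<\infty$, then $r|\psi|$ is unbounded on $[0,T^*)\times\R^3$.
\end{lem}

\begin{proof}
Suppose it is bounded, and allow constants to depend on the solution and on $T^*$. By Kirchhoff's formula, $\|\Box^{-1}f\|_{L^2_t}\leqslant(-\Delta)^{-1}\|f\|_{L^2_t}$ pointwise in $x$. By Hardy's inequality $r^{-1}(-\Delta)^{-1}r^{-1}$ is bounded on $L^2$. Hence, with norms in $L^2([0,t]\times\R^3)$:
\begin{equation*}
 \|\psi\,\nabla\Box^{-1}J\|\ \lesssim\ \|r^{-1}\Box^{-1}\nabla J\|\ \lesssim\ \|r\nabla J\|\ \lesssim\ \|\nabla\psi\|\ .
\end{equation*}
Since $A$ is real, $\frac{d}{dt}\|\nabla\psi\|_{L^2}\lesssim\|\psi\nabla A\|_{L^2}$. Gronwall's inequality now bounds $\psi$ in $H^1$. Therefore $J$ and $\nabla\Box^{-1}J$ are bounded in $H^{1/2}\subset L^3$, and:
\begin{equation*}
 \|\nabla^2\Box^{-1}J(t)\|_{L^3}\ \lesssim\ \int_0^t\|J\|_{H^{3/2}}\ \lesssim\ \int_0^t\|\psi\|_{H^1}\|\psi\|_{H^2}\ .
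\end{equation*}
Differentiating \eqref{dirac} twice, we get $\frac{d}{dt}\|\psi\|_{H^2}\lesssim\|\psi\|_{H^2}+\int_0^t\|\psi\|_{H^2}$. So $\psi$ is bounded in $H^2$, a contradiction.
\end{proof}

\section{Function spaces and linear estimates}

\subsection{Function spaces}

We call a pair $(a_+,a_-)$ of nonnegative locally integrable functions on the half plane $r>0$ \emph{admissible} if there is a function $w(t,r)$ such that, in the sense of distributions:
\begin{equation*}
 0\leqslant w\leqslant1\ ,\qquad a_+\leqslant Lw\ ,\qquad a_-\leqslant\Lb w\ .
\end{equation*}
Such a $w$ is a version of Alinhac's ghost weight \cite{Al}. For example, $(q(v)^2,p(u)^2)$ and $(p(t)^2,p(t)^2)$ are admissible when $p,q$ are unit vectors in $L^2(\R)$.

We tile the half plane by the boxes $Q=[t_Q,t_Q+R)\times[R,2R)$ with $t_Q\in R\mathbb{Z}$, and write $Q\sim R$ to indicate the scale. On $Q$, both $u$ and $v$ lie in $I_Q=[t_Q-2R,t_Q+3R]$. For a pair of functions $f=(f_+,f_-)$ on the slab $0\leqslant t\leqslant T$, we define:
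\begin{align*}
 \|f\|_{\cF}^2\ &=\ \sup_{(a_+,a_-)\text{ admissible}}\ \iint a_+|f_+|^2+a_-|f_-|^2\ ,\\
 \|f\|_X\ &=\ \|f\|_{\cF}+\sup_R\Big(\sum_{Q\sim R}\|\mathbf{1}_Qf\|_{\cF}^2\Big)^{\frac12}\ ,\\
 \|f\|_Z^2\ &=\ \int\sup_r|f_+(u+r,r)|^2du+\int\sup_r|f_-(v-r,r)|^2dv\ .
\end{align*}
The norms of a spinor $\Psi$ are those of the pair $(|\Psi_+|_0,|\Psi_-|_0)$. The norm $X$ controls $\|\Psi\|_{L^\infty_tL^2_{r,\omega}}$ and $\sup_RR^{-1/2}\|\Psi\|_{L^2(r<R)}$. Norms like $Z$ are familiar from the one dimensional Dirac equation; see \cite{Ca}. For sources we use the dual norm $\|F\|_{\cF^*}=\sup\{|\iint\langle F,\Phi\rangle|:\|\Phi\|_{\cF}\leqslant1\}$.

For a one--form $B$, let $\|B\|_Y$ be the least constant such that, for all nonnegative pairs $f,h$:
\begin{equation*}
 \iint|B_L|_sf_+h_++|B_{\Lb}|_sf_-h_-+|B_T|_s(f_+h_-+f_-h_+)\ \leqslant\ \|B\|_Y\|f\|_X\|h\|_{\cF}\ .
\end{equation*}
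We also set $\|B\|_{Y_\infty}=\sup r|B_T|_s$. Write $B\Psi$ for $(B_0+\alpha\cdot\mathbf{B})\Psi$. By \eqref{product} and the structure of \eqref{polar}:
\begin{equation}
 \big\||K|^s(B\Psi)\big\|_{\cF^*}\ \lesssim\ \|B\|_Y\big\||K|^s\Psi\big\|_X\ . \label{bilinear}
\end{equation}

We say that $B$ has \emph{cost} at most $m$ on a set if there is an admissible pair such that, on this set:
\begin{equation*}
 |B_L|_s\leqslant ma_+\ ,\qquad |B_{\Lb}|_s\leqslant ma_-\ ,\qquad |B_T|_s\leqslant m\sqrt{a_+a_-}\ .
\end{equation*}
Thus a tangential form with $|B_T|_s\leqslant p(u)q(v)$ has cost at most $\|p\|_{L^2}\|q\|_{L^2}$. Any form has cost $\lesssim R\sup_Q|B|_s$ on a box $Q\sim R$. The Cauchy--Schwarz inequality gives the two criteria:
\begin{align}
 \|B\|_Y\ &\leqslant\ 2m\ , &&\text{if $B$ has cost $m$ on the slab,}\label{crit1}\\
 \|B\|_Y\ &\leqslant\ 2\sum_R\Big(\sum_{Q\sim R}m_Q^2\Big)^{\frac12}\ , &&\text{if $B$ has cost $m_Q$ on each $Q$.}\label{crit2}
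\end{align}

\subsection{The Dirac equation with a Coulomb potential}

In the rest of this section, $V(t,r)$ is a real, bounded, Lipschitz function on $\R\times[0,\infty)$ with:
\begin{equation}
 r|V|+r^2|\partial_tV|\ \leqslant\ \delta\ , \label{Vbound}
\end{equation}
where $\delta$ is a small absolute constant. No constant below depends on $V$ or on $T$.

\begin{prop}[Main linear estimate]\label{linear}
Let $\psi\in C([0,T];L^2)$ solve the equation $(\partial_t-iV+\alpha\cdot\nabla)\psi=F/r$, with $F\in L^1_tL^2_{r,\omega}$. Then $\Psi=r\psi$ satisfies:
\begin{equation}
 \|\Psi\|_X+\big\||K|^{-\frac12}\Psi\big\|_Z\ \lesssim\ \|\psi(0)\|_{L^2}+\|F\|_{\cF^*}\ . \label{linest}
\end{equation}
\end{prop}

The equation commutes with $|K|$. In the next two lemmas $\psi$ is a solution on $\R\times\R^3$ with $F=0$, with $\psi(0)\in H^1$ of unit $L^2$ norm, and with $|K|\Psi=\kappa\Psi$. At fixed $r$ we write $\|\cdot\|$ for the norm of $L^2_{t,\omega}$. A hat denotes the unitary Fourier transform in $t$, with $\partial_t$ corresponding to $-i\tau$. We set:
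\begin{equation*}
 \|f\|_{(\lambda)}=\big\|(1+|\tau|/\lambda)^{-\frac14}\widehat f\,\big\|\ ,\qquad N(r)=\|\Psi(\cdot,r)\|_{(\kappa/r)}\ .
\end{equation*}
If $\lambda r\geqslant1$, then multiplication by $V(\cdot,r)$ has norm $O(\delta/r)$ both for $\|f\|$ and for $\|f\|+\lambda^{-1}\|\partial_tf\|$. By interpolation and duality:
\begin{equation}
 \|Vf\|_{(\lambda)}\ \lesssim\ \delta r^{-1}\|f\|_{(\lambda)}\ ,\qquad\lambda r\geqslant1\ . \label{Vmult}
\end{equation}

\begin{lem}[Local decay]\label{morawetz}
One has:
\begin{equation}
 \int_0^\infty N(r)^2\,\frac{dr}r\ \lesssim\ 1\ ,\qquad \|\Psi(\cdot,r)\|^2\ \lesssim\ 1+N(r)^2\quad\text{for a.e. } r\ . \label{decay}
\end{equation}
\end{lem}

For the static Coulomb potential, related smoothing estimates were obtained by spectral methods in \cite{CS}. We use a multiplier of Morawetz type instead.

\begin{proof}
First multiply $\Psi$ by a smooth cutoff $\chi(t/T')$. This produces a source $F$ with $\|F\|_{L^2_{t,r,\omega}}\|\Psi\|_{L^2_{t,r,\omega}}\lesssim1$, uniformly in $T'$. Now $\psi\in H^1(\R^4)$, so the integral in \eqref{decay} is finite, and $\|\Psi(\cdot,r)\|\to0$ as $r\to0$ and as $r\to\infty$.

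Put $y=r|\tau|/\kappa$, $\sigma_1=\operatorname{sgn}(\tau)\alpha_r$, $\sigma_3=K/\kappa$ and $\sigma_2=i\sigma_1\sigma_3$. The $\sigma_j$ obey the Pauli relations, and the equation is:
\begin{equation*}
 r\partial_r\widehat\Psi\ =\ \kappa(\sigma_3+iy\sigma_1)\widehat\Psi+r\alpha_r(iV\Psi+F)^{\wedge}\ .
\end{equation*}
For a Hermitian multiplier $\Xi(y)$, define:
\begin{equation*}
 \mathcal{D}\Xi\ =\ y\,\Xi'+\kappa\big(\Xi\sigma_3+\sigma_3\Xi+iy[\Xi,\sigma_1]\big)\ .
\end{equation*}
If $\Xi=q_0+q_2\sigma_2+q_3\sigma_3$, the expression in parentheses is $2q_3+2(q_0+yq_2)\sigma_3-2yq_3\sigma_2$. So for $c\geqslant1$ we find:
\begin{equation*}
 \Xi_c=\frac{y-\sigma_2}{c+y}+\frac{\sigma_3}{2\kappa(c+y)^2}\ ,\qquad \mathcal{D}\Xi_c=\frac{1+cy}{(c+y)^2}-\frac{y\,\sigma_3}{\kappa(c+y)^3}\ .
\end{equation*}
Since $(1+cy)(c+y)\geqslant4y$, we have $\mathcal{D}\Xi_c\geqslant\frac34(1+cy)(c+y)^{-2}$. This is $\gtrsim1$ when $1+y\leqslant c\leqslant2+2y$. Also $|\Xi_c-1|\leqslant3c/(c+y)$. Hence the average $\Xi=\frac12\int_1^\infty\Xi_c\,c^{-3/2}dc$ satisfies:
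\begin{equation*}
 \mathcal{D}\Xi\ \gtrsim\ (1+y)^{-\frac12}\ ,\qquad |\Xi-1|\ \lesssim\ (1+y)^{-\frac12}\ .
\end{equation*}
Let $h(r)=\int\langle\Xi\widehat\Psi,\widehat\Psi\rangle\,d\tau$. Then, for an absolute $c_0>0$:
\begin{equation*}
 h'(r)\ \geqslant\ \frac{c_0}rN(r)^2+2\re\int\big\langle\Xi\alpha_r(iV\Psi+F)^\wedge,\widehat\Psi\big\rangle\,d\tau\ .
\end{equation*}
The operator $iV\alpha_r$ is skew--adjoint, so in the term containing $V$ we may replace $\Xi$ by $\Xi-1$. By \eqref{Vmult} that term is $O(\delta N^2/r)$. For small $\delta$ we get $h'\geqslant c_0N^2/(2r)-C\|F\|\|\Psi\|$. Integration over $(0,\infty)$ gives the first estimate. Integration over $(r,\infty)$ gives $h(r)\leqslant C$, which implies the second.

Finally let $T'\to\infty$. By Fatou's lemma the original $\Psi(\cdot,r)$ lies in $L^2_{t,\omega}$ for a.e.\ $r$, and both estimates pass to the limit.
\end{proof}

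\begin{lem}[Maximal estimate along light rays]\label{maximal}
One has $\|\Psi\|_Z\lesssim\kappa^{1/2}$.
\end{lem}

\begin{proof}
By time reversal it is enough to treat $\Psi_+$. Let $D=L-iV$, so that $\big|L|f|_0\big|\leqslant|Df|_0$. Let $Z_R$ be the first part of the norm $Z$ with the supremum restricted to $R\leqslant r\leqslant2R$. Integrating along rays gives:
\begin{equation}
 \|f\|_{Z_R}^2\ \lesssim\ \int_R^{2R}\big(R^{-1}\|f\|^2+\|f\|\,\|Df\|\big)\,dr\ . \label{raysob}
\end{equation}
We put $N_R^2=\int_R^{2R}N^2\,dr/r$, so that $\sum N_R^2\lesssim1$.

Let $S_\lambda$ be a smooth cutoff in time frequency, equal to one for $|\tau|\leqslant\lambda$ and to zero for $|\tau|\geqslant2\lambda$. The commutator $[S_\lambda,V]$ has kernel $\check S_\lambda(t-t')(V(t')-V(t))$. Schur's test, applied to this kernel and to its $t'$ derivative, shows that:
\begin{equation}
 \|[S_\lambda,V]f\|\ \lesssim\ \lambda^{-1}r^{-2}\|f\|_{(\lambda)}\ . \label{comm}
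\end{equation}
For $m=S_{2\lambda}-S_\lambda$ or $m=1-S_\lambda$, define:
\begin{equation*}
 \Upsilon_m=\frac K{2r}\,\partial_t^{-1}m\Psi_-\ ,\qquad \Phi_m=m\Psi_+-\Upsilon_m\ .
\end{equation*}
By \eqref{polar} we have $L\Psi_-=2\partial_t\Psi_--iV\Psi_-+r^{-1}K\Psi_+$. Therefore the term $r^{-1}Km\Psi_-$ cancels from $D\Phi_m$, leaving:
\begin{equation*}
 D\Phi_m=i[m,V]\Psi_++(r^{-1}+iV)\Upsilon_m-\frac K{2r}\,\partial_t^{-1}m\big(r^{-1}K\Psi_+-iV\Psi_-\big)\ .
\end{equation*}
Suppose that $y=\lambda r/\kappa\geqslant1$. Then $\|\Psi\|_{(\lambda)}\leqslant y^{1/4}N$, so \eqref{Vmult} and \eqref{comm} give:
\begin{equation}
 \|\Upsilon_m\|\lesssim y^{-\frac34}N\ ,\qquad \|D\Phi_m\|\lesssim\frac\kappa r\,y^{-\frac34}N\ . \label{corr1}
\end{equation}
When $m=S_{2\lambda}-S_\lambda$ we have in addition:
\begin{equation}
 \|\Phi_m\|\lesssim y^{\frac14}N\ ,\qquad \|D\Upsilon_m\|\lesssim\frac\kappa r\,y^{\frac14}N\ . \label{corr2}
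\end{equation}

Now fix $R$. Let $\lambda_j=2^j\kappa/R$ and $m_j=S_{2\lambda_j}-S_{\lambda_j}$. Choose $n$ with $\kappa\leqslant2^n<2\kappa$, and put $\Phi^R=\Phi_{1-S_{\lambda_n}}$. Then:
\begin{equation*}
 \Psi_+\ =\ S_{\lambda_0}\Psi_++\sum_{0\leqslant j<n}\Phi_{m_j}+\sum_{j\geqslant0}\Upsilon_{m_j}+\Phi^R\ .
\end{equation*}
For $R\leqslant r\leqslant 2R$, the first term $f$ obeys $\|f\|\lesssim N$ and $\|Df\|\lesssim\kappa N/r$. So its $Z_R$ norm is $O(\kappa^{1/2}N_R)$. By \eqref{raysob}, \eqref{corr1} and \eqref{corr2}, the $j$th term of either sum has $Z_R$ norm $O(\kappa^{1/2}2^{-j/4}N_R)$. These contributions are square summable in $R$, as required.

We treat $\Phi^R$ as in the proof of Cotlar's inequality. By \eqref{decay} there are arbitrarily large $r_*$ with $\|\Psi(\cdot,r_*)\|\lesssim1$. For $R\leqslant r\leqslant2R\leqslant r_*$:
\begin{equation*}
 |\Phi^R(u+r,r)|_0\ \leqslant\ |\Phi^R(u+r_*,r_*)|_0+\int_R^{r_*}|D\Phi^R(u+r',r')|_0\,dr'\ .
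\end{equation*}
The kernel of $\partial_t^{-1}(1-S_\lambda)$ is $O((1+\lambda|t|)^{-2})$. Hence the first term is bounded by $C\cM(|\Psi(\cdot,r_*)|_0)(u+r_*)$, which is independent of $R$ and has $L^2_u$ norm $O(1)$. In the second term $y\sim\kappa r'/R$, so by \eqref{corr1} its $L^2_u$ norm is at most:
\begin{equation*}
 C\kappa^{\frac14}\sum_{R'\geqslant R}(R/R')^{\frac34}N_{R'}\ .
\end{equation*}
This is square summable in $R$. Letting $r_*\to\infty$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
By translating in $r$, mollifying, and using Fatou's lemma, we need only consider admissible pairs $(Lw,\Lb w)$ with $w$ smooth up to $r=0$.

Suppose first that $F=0$, and extend the solution to all times. Multiplying \eqref{charge} by $w$ bounds the norm $\cF$. Multiplying it by $w$ times a bump function adapted to $Q\sim R$ gives $\|\mathbf{1}_Q\Psi\|_{\cF}^2\lesssim R^{-1}\iint_{Q^*}|\Psi|_0^2$, where $Q^*=\{|t-t_Q|<2R,\ R/2<r<4R\}$. So \eqref{linest} follows from Lemmas \ref{morawetz} and \ref{maximal}, by orthogonality in $\kappa$ and density.

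Now let $\psi(0)=0$, and let $U(t,t')$ be the unitary propagator for $\Psi$. Each norm on the left of \eqref{linest} is comparable to a supremum of norms $\|\mathcal{T}\Psi\|_{L^2_{t,r,\omega}}$. Here $\mathcal{T}$ multiplies $\Psi_\pm$ by bounded nonnegative functions of $(t,r)$, and may include the factor $|K|^{-1/2}$. By the homogeneous estimate and duality:
\begin{equation}
 \Big\|\int_0^TU(0,t)\mathcal{T}h(t)\,dt\Big\|_{L^2}\ \lesssim\ \|h\|_{L^2}\ . \label{dual}
\end{equation}
Let $\Phi[h](t)=\int_t^TU(t,t')\mathcal{T}h(t')\,dt'$. Since $\iint\langle\mathcal{T}\Psi,h\rangle=\iint\langle F,\Phi[h]\rangle$, it suffices to prove $\|\Phi[h]\|_{\cF}\lesssim\|h\|_{L^2}$. Writing $G_c=\{w>c\}$, we get from \eqref{charge}:
\begin{equation*}
 \iint Lw\,|\Phi[h]_+|_0^2+\Lb w\,|\Phi[h]_-|_0^2\ \leqslant\ \int_0^1 2\re\iint_{G_c}\langle\mathcal{T}h,\Phi[h]\rangle\ dc\ .
\end{equation*}
Because $\partial_tw\geqslant|\partial_rw|$, the set $G_c$ contains its own causal future. By finite speed of propagation, $\Phi[h]=\Phi[\mathbf{1}_{G_c}h]$ on $G_c$. By \eqref{charge} again, the integrand on the right equals $\|\Phi[\mathbf{1}_{G_c}h](0)\|_{L^2}^2$. This is $O(\|h\|_{L^2}^2)$ by \eqref{dual}.
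\end{proof}

\section{Two preliminary estimates}

The first estimate says that the kernel in \eqref{green} has bounded variation along causal curves. We allow $u'=-\infty$, in which case $z=(v'-t)/r$. This covers the kernel in \eqref{plane}.

\begin{lem}[Monotone majorant]\label{monotone}
For fixed $-\infty\leqslant u'<v'$ there is a function $W(t,r)$, with $0\leqslant W\lesssim1$, such that as measures on $r>0$:
\begin{equation*}
 |L\cK f|_{s-2}\leqslant|f|_{s-\frac32}\,LW\ ,\qquad |\Lb\cK f|_{s-2}\leqslant|f|_{s-\frac32}\,\Lb W\ .
\end{equation*}
\end{lem}

\begin{proof}
By \eqref{zform}, $z$ is decreasing in $u$ and in $v$ on the set $u'<u<v'<v$. Extend it by $1$ where $u\leqslant u'$ or $v\leqslant v'$, and by $-1$ where $u\geqslant v'$. The extension is continuous and nonincreasing in both variables. The functions $H_1=\mathbf{1}_{\{u>u',\,v>v'\}}$ and $H_2=\mathbf{1}_{\{u\geqslant v'\}}$ are nondecreasing, and $\cK=(H_1-H_2)\cP(z)$. By \eqref{leg0} and \eqref{leg1} we may take:
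\begin{equation*}
 W\ =\ C\Big(H_1+H_2+\int_z^1(1-y^2)^{-\frac34}\,dy\Big)\ . \qedhere
\end{equation*}
\end{proof}

The second estimate supplies the $\ell^1$ summation in \eqref{crit2}, although the spinor lies only in $L^2$. The use of $L^p$ averages with $p<2$ for this purpose is familiar from refined restriction estimates \cite{MVV}. For $0\leqslant g\in L^2(\R)$ and $Q\sim R$, set:
\begin{equation*}
 g_{R'}(t)=\Big(\frac1{R'}\int_{|y-t|\leqslant8R'}g(y)^{\frac32}\,dy\Big)^{\frac23}\ ,\qquad \mu_Q=R\,g_R(t_Q)\sum_{R'\geqslant R}g_{R'}(t_Q)\ .
\end{equation*}

\begin{lem}[Summation over scales]\label{summation}
One has $\sum_R\big(\sum_{Q\sim R}\mu_Q^2\big)^{1/2}\lesssim\|g\|_{L^2}^2$.
\end{lem}

\begin{proof}
Let $R'\geqslant R$ and $p\in\{\frac32,4\}$. The sequence $(g_{R'}(t_Q))_{Q\sim R}$ has $\ell^p$ norm $\lesssim R^{-1/p}\|g\|_{L^p}$ and $\ell^\infty$ norm $\lesssim R'^{-1/p}\|g\|_{L^p}$. So its $\ell^4$ norm is $\lesssim(RR')^{-1/4}\gamma_{R'}$, where:
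\begin{equation*}
 \gamma_R\ =\ R^{-\frac16}\inf_{g=g_1+g_2}\big(\|g_1\|_{L^{3/2}}+R^{\frac5{12}}\|g_2\|_{L^4}\big)\ .
\end{equation*}
The real interpolation identity $(L^{3/2},L^4)_{2/5,2}=L^2$ gives $\sum\gamma_R^2\lesssim\|g\|_{L^2}^2$. By H\"older's inequality, the sum in the lemma is $\lesssim\sum_{R'\geqslant R}(R/R')^{1/4}\gamma_R\gamma_{R'}\lesssim\|g\|_{L^2}^2$.
\end{proof}

\section{Decomposition of the potential}\label{gauge}

We now fix the smooth Lorenz gauge solution on a slab $0\leqslant t\leqslant T<T^*$. Let $A^{free}=(0,\mathbf{A}^{free})$, where $\mathbf{A}^{free}$ is the free wave with data $(\mathbf{a},\dot{\mathbf{a}})$. Then $A'=A-A^{free}$ also solves \eqref{maxwell}, and $\mathbf{A}'=\Box^{-1}\mathbf{J}$. With $\mathbf{E}'$ the electric field of $A'$, we introduce the following gauge invariant functions of $(t,r,\omega)$:
\begin{equation*}
 e=r\,x\cdot\mathbf{E}'\ ,\qquad \rho_\pm=|\Psi_\pm|^2\ ,\qquad f=\Lb\rho_--L\rho_+\ ,\qquad \mathbf{j}=r\mathbf{J}_T\ .
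\end{equation*}
Note that $r^2|\psi|^2=\rho_++\rho_-$ and $r^2\omega\cdot\mathbf{J}=\rho_+-\rho_-$. The spherical average of the Coulomb potential is:
\begin{equation}
 V(t,r)=-\int_r^\infty q(t,r')\frac{dr'}{r'^2}\ ,\qquad q(t,r)=\frac1{4\pi}\int_0^r|\Psi(t,r')|_0^2\,dr'\ . \label{Vdef}
\end{equation}
By \eqref{charge} we have $|\partial_tq|\leqslant|\Psi|_0^2$. Therefore \eqref{Vbound} holds with $\delta\lesssim\eps^2$. We extend $V$ outside the slab so as to be constant in $t$.

\subsection{The angular Hodge gauge}

Our first change of gauge is a form of the classical Debye representation. Let $\vec\Omega=x\times\nabla$. The operator $\mathbb{T}\mathbf{X}=\vec\Omega\Dw^{-1}(\vec\Omega\cdot\mathbf{X})$ projects onto tangential fields which are divergence free on each sphere. It commutes with $\Box$ and is bounded on $H^\sigma(\Sp)$. With a bar denoting the spherical mean, set:
\begin{equation*}
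 \vartheta_1\ =\ -\Dw^{-1}\operatorname{div}_\omega(rA'_T)-\int_0^r\overline{\omega\cdot\mathbf{A}'}\,dr'+\vartheta_0(t)\ .
\end{equation*}
The form $A'+d\vartheta_1$ has tangential part $\mathbb{T}\mathbf{A}'=r^{-1}\mathbb{T}\cG\mathbf{j}$, and its radial part $b_r$ has mean zero. By Gauss' law, the mean of its temporal part has radial derivative $q/r^2$. We choose $\vartheta_0$, with $\vartheta_0(0)=0$, so that the temporal part is $V+b_0$ with $b_0$ of mean zero.

The definition of $e$, Gauss' law, and the radial part of Amp\`ere's law now read:
\begin{align*}
 e\ &=\ q+r^2(\partial_rb_0-\partial_tb_r)\ ,\\
 \partial_re+\Dw b_0\ &=\ \rho_++\rho_-\ ,\\
 \partial_te+\Dw b_r\ &=\ \rho_--\rho_+\ .
\end{align*}
It follows that:
\begin{equation}
 b_0+b_r=\Dw^{-1}(2\rho_--Le)\ ,\qquad b_0-b_r=\Dw^{-1}(2\rho_++\Lb e)\ , \label{debye}
\end{equation}
and that $r\Box(e/r)=(\partial_t^2-\partial_r^2-r^{-2}\Dw)e=f$. In particular $f/r=-x\cdot\partial_t\mathbf{J}-(x\cdot\nabla+2)|\psi|^2$ is Schwartz in $x$. We write:
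\begin{equation*}
 e\ =\ e^0+\cG f\ ,
\end{equation*}
where $e^0/r$ is the free wave with data $(x\cdot\nabla\Delta^{-1}|\psi_0|^2,\,-x\cdot\mathbf{J}(0))$.

\subsection{Removing the outgoing radiation}

The term $\Lb e$ in \eqref{debye} is still too rough, because it collects the waves emitted at all smaller distances from the origin. Let $\eta$ be a smooth function with $\eta(y)=0$ for $y\leqslant2$ and $\eta(y)=1$ for $y\geqslant4$. Define:
\begin{equation*}
 e^{far}=\frac12\iint_{t'>0}\eta(r/r')\,\cK f\,dt'dr'\ ,\qquad e^{near}=\cG f-e^{far}\ .
\end{equation*}
Our final gauge function is $\vartheta=\vartheta_1-\Dw^{-1}e^{far}$. It vanishes at $t=0$ and does not depend on $T$. We have arrived at:
\begin{equation*}
 A+d\vartheta\ =\ V\,dt+B\ ,\qquad B=A^{free}+B^0+B^1\ ,
\end{equation*}
where $B^0_L=-\Dw^{-1}Le^0$, $B^0_{\Lb}=\Dw^{-1}\Lb e^0$, $B^0_T=0$, and:
\begin{equation}
\begin{split}
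 B^1_L\ &=\ \Dw^{-1}\big(2\rho_--Le^{near}-2Le^{far}\big)\ ,\\
 B^1_{\Lb}\ &=\ \Dw^{-1}\big(2\rho_++\Lb e^{near}\big)\ ,\\
 rB^1_T\ &=\ \mathbb{T}\cG\mathbf{j}-\nabla_\omega\Dw^{-1}e^{far}\ .
\end{split}\label{B1}
\end{equation}

\begin{rem}\label{qualitative}
This gauge is regular enough for the computations below. The function $\vartheta_1$ is smooth in $(t,r,\omega)$ up to $r=0$, where it is independent of $\omega$. The contribution of a single time $t'$ to $e^{far}$ is an integral over $|u-t'|<r'<r/2$, on which $|\partial_{t,r}z|\lesssim1/r'$. Since $f/r$ is Schwartz, this contribution is $O(\min(1,r^2))$ and Lipschitz in $(t,r)$, in every $H^\sigma(\Sp)$. The same holds for $e^{far}$, and for $\partial_te^{far}$ because the kernel is invariant under time translation. Hence $e^{i\vartheta}\psi$, its time derivative, and all their angular derivatives are Lipschitz and rapidly decreasing on the slab. The forms $B$ and $\partial_tB$ have finite $Y_\infty$ norms, and their angular derivatives grow at most polynomially.
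\end{rem}

\subsection{List of estimates}

We regard $B^1$ as a linear function of $(\rho_+,\rho_-,f,\mathbf{j})$. The next two sections are devoted to the following proposition.

\begin{prop}[Estimates for the potential]\label{potential}
Uniformly in $T$:
\begin{align}
 \|A^{free}\|_Y+\|A^{free}\|_{Y_\infty}\ &\lesssim\ \eps\ ,\label{est_free}\\
 \|B^0\|_Y\ &\lesssim\ \eps^2\ .\label{est_data}
\end{align}
Furthermore, suppose that $0\leqslant g\in L^2(\R)$ and that on the slab:
\begin{equation}
 |\rho_+|_{s-2}\leqslant g(u)^2\ ,\quad |\rho_-|_{s-2}\leqslant g(v)^2\ ,\quad |f|_{s-\frac32}+|\mathbf{j}|_{s-\frac12}\leqslant\frac{g(u)g(v)}r\ . \label{hyp}
\end{equation}
Then:
\begin{equation}
 \|B^1\|_Y+\|B^1\|_{Y_\infty}\ \lesssim\ \|g\|_{L^2}^2\ . \label{est_quad}
\end{equation}
\end{prop}

\section{Estimates for the potential I. The terms determined by the data}

\begin{proof}[Proof of estimate \eqref{est_free}]
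The norms $Y$ and $Y_\infty$ are invariant under dyadic rescaling. By the $\ell^1$ structure of the Besov norm, we may assume that the data have frequency $\sim1$. The function $k$ in \eqref{plane} is then $\partial_y\mathbf{k}$, where $\mathbf{k}=-\frac1{4\pi}(\partial_y\cR\mathbf{a}+\cR\dot{\mathbf{a}})$. Set $p(y)=|\mathbf{k}(y)|_{s+2}+|\partial_y\mathbf{k}(y)|_{s+2}$. The Fourier slice theorem gives $\|p\|_{L^2}+\|p\|_{L^\infty}\lesssim\eps$. It also gives $\theta\cdot\mathbf{k}(y,\theta)=0$, since the data are divergence free. Let $p_Q=\|p\|_{L^2(I_Q)}$, so that $\sum_{Q\sim R}p_Q^2\lesssim\eps^2$.

By \eqref{plane} and \eqref{leg0}, $|\mathbf{A}^{free}|_s\lesssim R^{-1/2}p_Q$ on $Q\sim R$. So the cost on $Q$ is $O(R^{1/2}p_Q)$. For large $R$ we integrate by parts:
\begin{equation*}
 \mathbf{A}^{free}\ =\ \frac{\mathbf{k}(v,\omega)-\mathbf{k}(u,-\omega)}r-\frac1{r^2}\int_u^v\cP'\Big(\frac{y-t}r\Big)\mathbf{k}(y)\,dy\ .
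\end{equation*}
By \eqref{leg1} this gives the $Y_\infty$ bound, and shows that the second term is $O(R^{-3/2}p_Q)$ on $Q$. The first term is tangential, and on $Q$ it is bounded by $R^{-1}(p(u)+p(v))\mathbf{1}_{I_Q}(u)\mathbf{1}_{I_Q}(v)$. Both terms therefore have cost $O(R^{-1/2}p_Q)$. Since $\min(R^{1/2},R^{-1/2})$ is summable, \eqref{crit2} applies.
\end{proof}

\begin{proof}[Proof of estimate \eqref{est_data}]
Let $\rho=r^2|\psi_0|^2$ and $j=r^2\omega\cdot\mathbf{J}(0)$. By \eqref{product}, $\int(|\rho|_s+|j|_s)\,dr\lesssim\eps^2$. The second datum of $e^0/r$ contributes $-\frac12\int\cK j(r')\,dr'$ to $e^0$, with $t'=0$.

The first datum is $\Delta^{-1}(x\cdot\nabla+2)|\psi_0|^2$. By scaling, $\cR(x\cdot\nabla+2)=y\partial_y\cR$. So its contribution is given by \eqref{plane}, with:
\begin{equation*}
 k(y)\ =\ -\frac12\,y\,\partial_y\int_{|y|}^\infty\cP(y/r)\rho(r)\,\frac{dr}r\ .
\end{equation*}
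By \eqref{leg1}:
\begin{equation*}
 |k(y)|_{s-\frac32}\ \lesssim\ \big|\rho(|y|)\big|_s+|y|\int_{|y|}^\infty\Big(1-\frac{y^2}{r^2}\Big)^{-\frac34}|\rho(r)|_s\,\frac{dr}{r^2}\ ,
\end{equation*}
whose integral in $y$ is $O(\eps^2)$. Thus $e^0$ is a superposition of kernels $\cK$ with total mass $O(\eps^2)$ in $H^{s-3/2}(\Sp)$. The corresponding superposition of the functions $W$ of Lemma \ref{monotone} shows that $B^0$ has cost $O(\eps^2)$ on the slab. Now apply \eqref{crit1}.
\end{proof}

\section{Estimates for the potential II. The quadratic terms}

\begin{proof}[Proof of estimate \eqref{est_quad}]
We go through the terms of \eqref{B1}. On the support of $\cK$ we use the variables:
\begin{equation*}
 a=u-u'>0\ ,\qquad b=v'-u\in(0,d)\ ,\qquad d=v-u=2r\ .
\end{equation*}
Then $2r'=a+b$, and by \eqref{zform}:
\begin{equation}
 1-z^2=\frac{4ab(d-b)(a+d)}{d^2(a+b)^2}\ ,\qquad |\partial_vz|=\frac{2ab}{d^2(a+b)}\ . \label{abz}
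\end{equation}

\emph{The terms $\rho_\pm$.} These contribute $O(g(v)^2)$ to $|B^1_L|_s$ and $O(g(u)^2)$ to $|B^1_{\Lb}|_s$. So they have cost $O(\|g\|_{L^2}^2)$ on the slab.

\emph{The term $Le^{far}$.} On the support of $\eta$ we have $a+b\leqslant d/2$, so the jump of $\cK$ at $v=v'$ does not occur. There $1-z^2\sim ab/(a+b)^2$, and by \eqref{abz}:
\begin{equation*}
 |\partial_vz|(1-z^2)^{-\frac34}+|L\,\eta(r/r')|\ \lesssim\ (a+b)/d^2\ .
\end{equation*}
Hence, by \eqref{leg0}, \eqref{leg1} and \eqref{hyp}:
\begin{equation*}
 |Le^{far}|_{s-2}\ \lesssim\ \frac1{d^2}\int_0^d\!\!\int_0^dg(u-a)g(u+b)\,da\,db\ \lesssim\ \cM g(v)^2\ .
\end{equation*}
This also has cost $O(\|g\|_{L^2}^2)$ on the slab.

\emph{The terms $e^{near}$.} On a box $Q\sim R$, only source points with $v'\in I_Q$ and $r'\geqslant R/4$ contribute. Their total mass in $H^{s-3/2}(\Sp)$ is bounded by:
\begin{equation*}
 C\int_{I_Q}g(v')\int_{v'-u'\geqslant R/2}\frac{g(u')}{v'-u'}\,du'\,dv'\ \lesssim\ \mu_Q\ .
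\end{equation*}
When $L$ or $\Lb$ falls on $\cK$ we use Lemma \ref{monotone}. When it falls on $\eta$ we get a factor $O(1/R)$. In both cases the cost on $Q$ is $O(\mu_Q)$. We conclude by \eqref{crit2} and Lemma \ref{summation}.

\emph{The tangential part.} It is here that we regain the half derivative. By \eqref{leg0} and \eqref{hyp}:
\begin{equation*}
 r|B^1_T|_s\ \lesssim\ \int_0^\infty\!\!\int_0^d(1-z^2)^{-\frac14}\,\frac{g(u-a)g(u+b)}{a+b}\,db\,da\ =\ I_1+I_2\ ,
\end{equation*}
where $I_1$ is the integral over the region $a\leqslant d$, $b\leqslant d/2$.

In $I_1$ the kernel is $O((ab)^{-1/4}(a+b)^{-1/2})$. Schur's test with the weight $a^{-1/2}$ gives $I_1\lesssim\|g\|_{L^2}^2$. For a second bound, integrate first in the smaller variable, using $\int_0^ba^{-1/4}g(u\pm a)\,da\lesssim b^{3/4}\cM g(u)$. This gives:
\begin{equation*}
 I_1\ \lesssim\ \cM g(u)\int_{u-d}^vg\ \lesssim\ r\,\cM g(u)\,\cM g(v)\ .
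\end{equation*}
So this part has cost $O(\|g\|_{L^2}^2)$ on the slab.

In $I_2$ we have $a+b\sim a+d$. By \eqref{abz}:
\begin{equation*}
 I_2\ \lesssim\ \int_0^d\Big(\frac{b(d-b)}{d^2}\Big)^{-\frac14}g(u+b)\,db\ \cdot\ \int_0^\infty\frac{g(u-a)}{a^{1/4}(a+d)^{3/4}}\,da\ .
\end{equation*}
By Cauchy--Schwarz the two factors are $O(d^{1/2}\|g\|_{L^2})$ and $O(d^{-1/2}\|g\|_{L^2})$. This completes the $Y_\infty$ bound. The singularities of the kernels lie in $L^3$, so H\"older's inequality also gives $I_2\lesssim\mu_Q$ on $Q$. This part therefore has cost $O(\mu_Q)$ on $Q$, and we use \eqref{crit2} and Lemma \ref{summation} once more.
\end{proof}

\section{Global regularity and scattering}

From now on $\Psi=re^{i\vartheta}\psi$, and we may assume $\psi_0\neq0$. Then $\Psi$ solves the equation of Proposition \ref{linear} with $F=iB\Psi$. By Remark \ref{qualitative} the sources below lie in $L^1(L^2)$, so every norm which we absorb is finite.

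\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: the scale invariant bound.} For $T<T^*$, define:
\begin{equation}
 g(y)\ =\ \sup_{u=y}|\Psi_+|_{s-\frac12}+\sup_{v=y}|\Psi_-|_{s-\frac12}\ ,\qquad\Gamma(T)=\|g\|_{L^2}\ , \label{gdef}
\end{equation}
where the suprema are taken over the slab, and are zero if the ray misses it. Thus $\Gamma\sim\||K|^{s-1/2}\Psi\|_Z$. By dominated convergence $\Gamma$ is continuous, and $\Gamma(0)\lesssim\eps$.

The sources $f$ and $\mathbf{j}$ only couple outgoing waves to incoming ones. Indeed, by \eqref{polar}, pointwise in $\omega$:
\begin{equation}
\begin{split}
 f\ &=\ 2\re\big\langle(-K/r+i\alpha\cdot B_T)\Psi_+,\Psi_-\big\rangle-2\re\big\langle(K/r+i\alpha\cdot B_T)\Psi_-,\Psi_+\big\rangle\ ,\\
 \mathbf{j}\ &=\ 2r^{-1}\re\langle\alpha_T\Psi_+,\Psi_-\rangle\ .
\end{split}\label{sources}
\end{equation}
Since $s-\frac12>1$, \eqref{product} shows that \eqref{hyp} holds with $g$ multiplied by $C(1+\|B\|_{Y_\infty})^{1/2}$. Proposition \ref{potential} gives:
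\begin{equation*}
 \|B\|_Y+\|B\|_{Y_\infty}\ \lesssim\ \eps+(1+\|B\|_{Y_\infty})\,\Gamma^2\ .
\end{equation*}
Proposition \ref{linear} applied to $|K|^s\Psi$, together with \eqref{bilinear}, gives:
\begin{equation*}
 \big\||K|^s\Psi\big\|_X+\Gamma\ \lesssim\ \|\Om^s\psi_0\|_{L^2}+\|B\|_Y\big\||K|^s\Psi\big\|_X\ .
\end{equation*}
If $\Gamma\leqslant\eps^{1/2}$ and $\eps_0$ is small, these two inequalities imply:
\begin{equation}
 \|B\|_Y+\|B\|_{Y_\infty}\lesssim\eps\ ,\qquad \big\||K|^s\Psi\big\|_X+\Gamma\ \lesssim\ \|\Om^s\psi_0\|_{L^2}\ . \label{apriori}
\end{equation}
By continuity, \eqref{apriori} holds for every $T<T^*$. It contains \eqref{stability}, and by Sobolev embedding on $\Sp$ it contains \eqref{envelope}. It remains to show that $T^*=\infty$.

\emph{Step 2: one time derivative.} Suppose $T^*<\infty$. Let $C_*$ denote constants which depend on the data and on $T^*$, but not on $T$. We write a dot for $\partial_t$, define $g_1$ by \eqref{gdef} with $\dot\Psi$ in place of $\Psi$, and set:
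\begin{equation*}
 \Lambda\ =\ \big\||K|^s\dot\Psi\big\|_X+\|g_1\|_{L^2}+\eps^{-1}\sup_r|\Psi(0,r)|_s^2\ .
\end{equation*}
The source in the equation for $\dot\Psi$ is $i(B\dot\Psi+\dot B\Psi+\dot V\Psi)$. By \eqref{linest}, \eqref{bilinear} and \eqref{apriori}:
\begin{equation}
 \Lambda\ \lesssim\ C_*+\eps\Lambda+\eps\|\dot B\|_Y+\big\|\dot V|K|^s\Psi\big\|_{L^1(L^2)}\ . \label{higher}
\end{equation}

The form $\dot B$ is the sum of $B^1(\dot\rho_+,\dot\rho_-,\dot f,\partial_t\mathbf{j})$ and of terms determined by the data. The latter are $\partial_tA^{free}$, $\partial_tB^0$, and the boundary terms at $t'=0$ in the integrals defining $\cG\mathbf{j}$, $e^{near}$ and $e^{far}$. They are bounded by $C_*$ in $Y_\infty$, and pointwise in $H^s(\Sp)$. For $e^{far}$ this was noted in Remark \ref{qualitative}. Everything else is expressed through this term and through free waves with Schwartz data, such as $\partial_te^0/r$. Bounded forms have cost $O(C_*T^*)$ on the slab.

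Differentiating \eqref{sources}, we see that $(\dot\rho_+,\dot\rho_-,\dot f,\partial_t\mathbf{j})$ satisfies \eqref{hyp} with $g$ replaced by a constant multiple of:
\begin{equation*}
 \big(\Lambda/\eps+\|\dot B\|_{Y_\infty}\big)^{\frac12}g+(\eps/\Lambda)^{\frac12}g_1\ .
\end{equation*}
So \eqref{est_quad} gives $\|\dot B\|_Y+\|\dot B\|_{Y_\infty}\lesssim C_*+\eps\Lambda+\eps^2\|\dot B\|_{Y_\infty}$. Hence $\|\dot B\|_Y\lesssim C_*+\eps\Lambda$.

For the last term of \eqref{higher}, put $R_0=\eps/\Lambda$. At each fixed $r$, the $L^2_{t,\omega}$ norms of $\Psi$ and $\dot\Psi$ are $O(\eps)$ and $O(\Lambda)$. Since $|\dot q|$ is bounded both by $|\Psi|_0^2$ and by $\int_0^r|\Psi|_0|\dot\Psi|_0\,dr'$, we have $\|\dot q(\cdot,r)\|_{L^1_t}\lesssim\eps^2\min(1,r/R_0)$. By \eqref{Vdef}:
\begin{equation*}
 \big\|\sup_{r\geqslant R}|\dot V|\big\|_{L^1_t}\ \lesssim\ \frac{\eps^2}{R_0}\Big(\frac{R_0}R\Big)^{\frac14}\ .
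\end{equation*}
Integrating $\partial_t|\Psi|_s^2$ and using the local $L^2$ bounds contained in $X$, we also have:
\begin{equation*}
 \sup_t\int_R^{2R}|\Psi(t,r)|_s^2\,dr\ \lesssim\ \min(\eps^2,R\,\eps\Lambda)\ =\ \eps^2\min(1,R/R_0)\ .
\end{equation*}
Summing over $R$, the last term of \eqref{higher} is $O(\eps^3/R_0)=O(\eps^2\Lambda)$. Altogether $\Lambda\lesssim C_*+\eps\Lambda$, and so $\Lambda\leqslant C_*$.

\emph{Step 3: continuation.} Integrating in $t$ at fixed $r$:
\begin{equation*}
 |\Psi(t,r)|_{s-\frac12}^2\ \lesssim\ |\Psi(0,r)|_{s-\frac12}^2+\|g\|_{L^2}\|g_1\|_{L^2}\ \leqslant\ C_*\ .
\end{equation*}
Thus $r|\psi|$ is bounded on $[0,T^*)\times\R^3$. This contradicts Lemma \ref{continuation}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scatter}]
A change of gauge multiplies $e^{-i\Theta}\psi$ by a phase depending only on $(u,\omega)$. So we may work in the gauge of Section \ref{gauge}. Let $g\in L^2$ be given by \eqref{gdef} with $T=\infty$. First:
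\begin{equation*}
 \int_0^\infty|\Psi_-(t,r)|_0^2\,dr\ \leqslant\ \int_t^\infty g(v)^2\,dv\ \longrightarrow\ 0\ .
\end{equation*}
Next, \eqref{polar} and \eqref{apriori} give $|L(e^{-i\Theta}\Psi_+)|_0\lesssim g(v)/r$. This is integrable along each outgoing ray for $r\geqslant1$. Hence $e^{-i\Theta}\Psi_+$ has a limit $\Psi_\infty(u)\in L^2(\Sp)$ along each such ray. Since $|\Psi_+|_0\leqslant g(u)$, dominated convergence gives convergence in $L^2(du\,d\omega)$ as $t\to\infty$. The identity for the norm follows from conservation of charge.
\end{proof}

\begin{rem}\label{mass}
Suppose that a mass term $-im\beta\psi$ is added to the right of \eqref{dirac}, where $\beta$ is the fourth Dirac matrix, and that $mT\leqslant\eps_0$. Since $\beta$ commutes with $K$, this adds $O(mT\||K|^s\Psi\|_X)$ to the right of \eqref{bilinear}. It also adds the smooth gauge invariant term $f_m=2m\re\langle i\beta\Psi,\alpha_r\Psi\rangle$ to $f$. We include $\cG f_m$ in $e^0$, and define $e^{near}$ and $e^{far}$ from $f-f_m$. By Lemma \ref{monotone} the new part of $B^0$ has cost $\lesssim\iint|f_m|_{s-3/2}\lesssim mT\,\Gamma^2$, and its time derivative has cost $\lesssim C_*+mT\eps\Lambda$. All of these terms are absorbed in Steps 1 and 2. Hence $T^*>\eps_0/m$, and \eqref{envelope} and \eqref{stability} hold for $|t|<\eps_0/m$.
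\end{rem}

\end{document}
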